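# Equidistribution of Mapping Class Group Orbits on Representation Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a connected compact Lie group, and consider a closed surface whose genus is at least two and, unless $K=SU(2)$, exceeds $\dim K$. We prove that every dense orbit of the mapping class group in a component of the moduli space of representations is equidistributed with respect to the symplectic volume, along a set of radii of logarithmic density one. We deduce a Sato–Tate law for the holonomies of simple closed geodesics.

## §0. Introduction.

Let $K$ be a connected compact Lie group, and let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with fundamental group $\pi$ and mapping class group $\Gamma$. Put $X=\mathrm{Hom}(\pi,K)/K$. Each component of $X$ carries a normalized symplectic volume, which we denote by $\mathrm{vol}$. It is $\Gamma$-ergodic, by Goldman [Go] for $SU(2)$ and by Pickrell and Xia [PX] in general. Ergodicity says nothing about any particular representation. Our purpose is to determine the distribution of individual orbits.

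Fix a filling geodesic current $\sigma$. The basic example is the Liouville current of a hyperbolic metric, for which $\ell(c)=i(c,\sigma)$ is hyperbolic length. Put
$$\|\gamma\|=i(\gamma\sigma,\sigma),\qquad \Gamma_L=\{\gamma\in\Gamma:\|\gamma\|\le L\}.$$
A set $\mathcal L\subset[1,\infty)$ has *logarithmic density one* if $\{t:e^t\in\mathcal L\}$ has density one. An orbit is *Zariski dense* if its preimage in $\mathrm{Hom}(\pi,K)$ lies in no real algebraic set of smaller dimension than its component. An orbit which is dense in its component has this property.

**Theorem (0.1).** *Suppose that $K=SU(2)$ or $g>\dim K$. If the orbit of $x=[\rho]\in X$ is Zariski dense, then there is a set $\mathcal L$ of logarithmic density one such that*
$$\frac1{|\Gamma_L|}\sum_{\gamma\in\Gamma_L}\delta_{\gamma x}\longrightarrow \mathrm{vol}\qquad(L\to\infty,\ L\in\mathcal L).$$

Previte and Xia [PrX] proved that a representation with dense image in $SU(2)$ has a dense orbit. We therefore obtain the following refinement of Mirzakhani's count of simple geodesics [Mi].

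**Corollary (0.2).** *In the situation of (0.1), let $c_0$ be an oriented essential simple closed curve, and let $f$ be a continuous class function on $K$. As $L\to\infty$ in $\mathcal L$, the mean of $f(\rho(c))$ over $\{c\in\Gamma c_0:\ell(c)\le L\}$ tends to $\int f(y(c_0))\,d\mathrm{vol}(y)$.*

*In particular, let $\rho:\pi\to SU(2)$ be any representation with dense image, and write $\mathrm{tr}\,\rho(c)=2\cos\theta_c$. Then the angles $\theta_c\in[0,\pi]$ of the nonseparating simple closed geodesics have the limiting distribution*
$$\frac{2}{\pi\,\zeta(2g-2)}\sum_{n\ge1}\frac{\sin^2 n\theta}{n^{2g-2}}\;d\theta .$$

In genus two this is $6\pi^{-3}\theta(\pi-\theta)\,d\theta$. By contrast, the set of all closed geodesics obeys the Haar law $\frac2\pi\sin^2\theta\,d\theta$ ([PP]).

There is a parallel result for random walks.

**Theorem (0.3).** *Suppose that $g>\dim K$. Let $L$ be sufficiently large, and let $\mu$ be the uniform measure on $\Gamma_L$. Then every $\mu$-stationary probability measure on $X$ is $\Gamma$-invariant. If the orbit of $x$ is Zariski dense, then almost every path of the $\mu$-walk from $x$ is equidistributed with respect to $\mathrm{vol}$.*

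Forni and Goldman [FG] proved that the Teichmüller flow on the flat $X$-bundle is mixing on each component; this concerns almost every $x$. Stationary measures were classified for the four-holed sphere, where the moduli spaces are surfaces, in [CDM].

We follow the general plan of [BQ] and [EMM]. We show that limit measures are invariant, and that they do not charge invariant subvarieties; then [PX] identifies them. The first step holds without restriction on the genus.

**Theorem (0.4).** *For every $K$ and every $g\ge2$, a measurable $\Gamma$-equivariant map from $\mathcal{PML}$, with the Thurston measure class, to the probability measures on $X$ is a.e. constant.*

Brown, Eskin, Filip and Rodriguez Hertz [BEFR] showed, for smooth actions, that a stationary measure is invariant if no invariant subbundle has its volume contracted, and that subharmonicity excludes such contraction. This use of subharmonicity goes back to [F] and [EM]. We need a fibered form of their criterion, which we prove in Appendix A by an entropy argument. For the second step we show that invariant subvarieties are symplectic and repelling. The bound on the genus enters here, through a use of Clifford's theorem which is due to Landesman and Litt [LL].

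We have not been able to remove the exceptional radii from (0.1), or the bound on the genus for general $K$. We also do not prove (0.3) for arbitrary generating sets.

**(0.5) Notation.** We put $h=6g-6$ and $n=2g\dim K$, and we fix an invariant inner product on $\mathfrak k$. The letters $C$ and $\epsilon$ denote positive constants which may vary. We use the following standard fact: if $T$ preserves a probability measure, $\Phi$ is measurable, and the coboundary $\Phi\circ T-\Phi$ is integrable, then its integral is zero.

## §1. Basic Notions and Boundary Maps.

### §1.1. Lifting the action.

Write $\pi$ as the quotient of the free group $F$ on $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$ by the relator $\prod[\alpha_i,\beta_i]$. Then $R=\mathrm{Hom}(\pi,K)$ is an algebraic subset of the $n$-manifold $M=\mathrm{Hom}(F,K)$.

Let $\tilde\Gamma$ be the group of automorphisms of $F$ which send the relator to a conjugate of itself. It maps onto $\Gamma$. It acts on $M$ by polynomial diffeomorphisms which preserve $R$ and commute with $K$. An *invariant subvariety* is an algebraic subset of $R$ preserved by $K\times\tilde\Gamma$. We identify measures on $X$ with $K$-invariant measures on $R$.

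At $\rho\in R$ we have the coboundaries and the cocycles of $\pi$,
$$B^1\subset Z^1\subset T_\rho M,\qquad Z^1/B^1=H_\rho:=H^1(\Sigma,\mathrm{Ad}\,\rho).\tag{1.1}$$
The space $B^1$ is a quotient of $\mathfrak k$, and evaluation on the relator embeds $T_\rho M/Z^1$ in $\mathfrak k$. The derivative of $\tilde\Gamma$ preserves the resulting norms on these two spaces, and the symplectic form on $H_\rho$.

Let $\mathcal T$ be Teichmüller space, with Teichmüller metric $d$ and a basepoint $o$. Kerckhoff's formula and the compactness of the space of projective currents give $\log\|\gamma\|=d(o,\gamma o)+O(1)$.

**Lemma (1.2).** *Each $\gamma\in\Gamma$ has a lift $\tilde\gamma\in\tilde\Gamma$ with $\log\mathrm{Lip}_M(\tilde\gamma^{\pm1})\le C(1+d(o,\gamma o))$.*

Proof of (1.2). Put $D=e^{2d(o,\gamma o)}$. Represent $\gamma$ by a $CD$-quasiconformal map of $o$ which fixes a given point, and puncture the surface there. By Wolpert's lemma, the images of the generators of $F$, and of their products in pairs, have hyperbolic length at most $CD$. These curves have bounded self-intersection, so their geodesics lie in a fixed compact set. Hence their cyclic word lengths are at most $CD$.

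It follows that the axes of the images of the generators pass within $CD$ of a common vertex of the Cayley tree. After an inner automorphism, these images have word length at most $CD$. The same applies to the inverse map. The product of the two automorphisms so obtained is conjugation by a word of length at most $CD^2$. Thus the first automorphism and its inverse are both given by words of length polynomial in $D$. //

### §1.2. Quadratic differentials.

Let $Q$ be the bundle of unit area quadratic differentials over $\mathcal T$. We regard functions on $\mathcal T$ as functions on $Q$. The action of $G=SL(2,\mathbb R)$ on $Q$ commutes with $\Gamma$. Let $a_t=\mathrm{diag}(e^t,e^{-t})$, and let $P$ be the upper triangular group with positive diagonal.

Let $\lambda^+(q),\lambda^-(q)\in\mathcal{ML}$ be the vertical and horizontal foliations. Then $\lambda^\pm(a_tq)=e^{\pm t}\lambda^\pm(q)$, and the unipotent subgroup of $P$ fixes $\lambda^-$. Thurston measure $d\lambda$ is homogeneous of degree $h$. We use the following known facts.

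(i) The map $(\lambda^+,\lambda^-)$ is a homeomorphism from the nonzero differentials onto the open set of filling pairs. On each Riemann surface there is exactly one differential with a given $\lambda^-$ ([GM], [HM]).

(ii) Taking the $d\lambda\times d\lambda$ measure of cones defines a $G$-invariant measure $dq$ on $Q$. It is finite and $a_t$-ergodic on $Q/\Gamma$, and $d(q,\Gamma o)$ is integrable there ([Ma2], [Ma3]).

(iii) Almost every $\lambda$ is uniquely ergodic without saddle connections ([Ma2]). For such $\lambda$, the only currents having zero intersection with $\lambda$ are its multiples. Moreover, if $\lambda^-(q)=\lambda^-(q')=\lambda$, then $d(a_{-t}q,a_{-t}q')\to0$ as $t\to\infty$ ([Ma1]; no shift of time is needed, because the extremal lengths of $\lambda$ agree).

(iv) On the space of currents, $L^{-h}\sum_\gamma\delta_{\gamma\sigma/L}$ converges to $c_\sigma d\lambda$, with $c_\sigma>0$ ([RS], extending [Mi]). In particular $|\Gamma_L|\asymp L^h$.

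Fix a torsion-free subgroup $\Gamma'$ of finite index. Let $B\subset Q$ be a Borel fundamental domain for $\Gamma'$, consisting of points nearest to $o$ in their orbits, and normalize $dq$ so that $B$ has mass one. For $w\in G$ and $q\in B$, define $\kappa(w,q)\in\Gamma'$ by $\kappa(w,q)wq\in B$.

For a $\Gamma$-space $Y$, this cocycle describes the action of $G$ on $(Q\times Y)/\Gamma'=B\times Y$. By (ii) and (1.2), $\log\mathrm{Lip}(\tilde\kappa(w,q)^{\pm1})$ is integrable in $q$, with a bound which is locally uniform in $w$.

**Lemma (1.3).** *There is a compact set $\Omega\subset Q$ such that*
$$\mathrm{meas}\{q\in\Omega:a_tq\in\gamma\Omega\}\ge\epsilon e^{-ht}\quad\text{whenever}\quad |t-\log\|\gamma\||\le1 .$$
*For any compact $\Omega$, the left side is at most $C_\Omega e^{-ht}$ for all $\gamma$ and $t$.*

Proof of (1.3). The cone on the set in question lies in $e^{-t}\gamma A\times A$, for a fixed bounded set $A\subset\mathcal{ML}$. This gives the upper bound.

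Now put $L=\|\gamma\|$. Choose $\lambda_1,\lambda_2$ independently and uniformly in $\{1\le i(\lambda,\sigma)\le2\}$. The map $\gamma^{-1}a_{\log L}$ sends
$$(\gamma\lambda_1/L,\ \lambda_2)\quad\text{to}\quad(\lambda_1,\ \gamma^{-1}\lambda_2/L).$$
We have $i(\gamma\lambda_1/L,\sigma)=i(\lambda_1,\gamma^{-1}\sigma/L)$, and $\gamma^{-1}\sigma/L$ belongs to the compact set $\{i(\cdot,\sigma)=1\}$. By (iii) and compactness, $\gamma\lambda_1/L$ lies in a fixed compact subset of $\mathcal{ML}\setminus0$ with probability at least $0.9$.

Every point of that subset forms a filling pair with a.e. $\lambda_2$, and filling is an open condition. Hence the first pair lies in a fixed compact set of filling pairs with probability at least $0.8$. By symmetry so does the second. Both events therefore occur on a set of first pairs of measure at least $\epsilon L^{-h}$. Rescale to unit area, and enlarge the compact set by the flow for times in $[-1,1]$. //

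### §1.3. Boundary maps.

A *boundary map* for $Y$ is a measurable equivariant map $\lambda\mapsto\nu_\lambda$ from $\mathcal{PML}$ to the probability measures on $Y$. It defines a $P$-invariant probability measure on $B\times Y$, with fibers $\nu_{\lambda^-(q)}$.

Fix a continuous, compactly supported, $SO(2)$-invariant function $\varphi\ge0$ on $Q$ which is positive on $\Omega$. Normalize it so that $\sum_\gamma\varphi(\gamma^{-1}q)$ has mean one on $B$. For $y\in Y$ put
$$m_q^{T,y}=\frac1T\int_0^T\sum_{\gamma\in\Gamma}\varphi(\gamma^{-1}a_{-t}q)\,\delta_{\gamma y}\,dt.\tag{1.4}$$
These are the fibers of the time average, under $a_t$, of a probability measure on $B\times Y$.

**Lemma (1.5).** *Let $Y$ be a compact metrizable $\Gamma$-space, let $y_j\in Y$, and let $T_j\to\infty$. A subsequence of $m^{T_j,y_j}$ converges, weakly against $L^1(Q;C(Y))$, to $\nu_{\lambda^-(q)}$ for some boundary map $\nu$.*

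Proof of (1.5). The families (1.4) are equivariant and uniformly bounded. Their masses tend to one a.e., by the ergodic theorem. So it suffices to show that $m^{T,y}_q-m^{T,y}_{q'}\to0$ in norm, uniformly in $y$, when $\lambda^-(q)$ and $\lambda^-(q')$ are proportional and as in (iii).

Replacing $q'$ by $a_sq'$ changes (1.4) by $O(|s|/T)$, so we may assume that the two foliations are equal. Suppose that $t_k\to\infty$ and that one of the sequences $\gamma_k^{-1}a_{-t_k}q$ and $\gamma_k^{-1}a_{-t_k}q'$ converges. By (iii) and (i), the other has the same limit. Hence
$$\sum_\gamma|\varphi(\gamma^{-1}a_{-t}q)-\varphi(\gamma^{-1}a_{-t}q')|\to0,$$
since this sum has boundedly many nonzero terms. //

## §2. Hodge Norms and Invariance.

### §2.1. Volumes of isotropic subspaces.

Let $\rho\in R$. Let $E$ be the complexification of the flat bundle $\mathrm{Ad}\,\rho$, with its bilinear form $\langle\,,\rangle$, and let $\mathcal K$ denote the canonical bundle. Each $\tau\in\mathcal T$ gives $H_\rho$ a Hodge norm, the least $L^2$ norm of a representative.

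For a nonzero isotropic subspace $V\subset H_\rho$, with basis $v_1,\dots,v_k$, put
$$u_V(\tau)=\log\|v_1\wedge\dots\wedge v_k\|_\tau .$$
This function is defined up to an additive constant. It is $k$-Lipschitz, by the quasiconformal distortion of $L^2$ norms. We put $u_0=0$.

We recall the variational formulas of [F], in a form suited to us. Fix $\tau_0$. Extend an orthonormal basis of $V$ to an orthonormal basis $e_1,\dots,e_m$ of a Lagrangian, and complete it to a symplectic basis by means of the Hodge star. The period matrix $\Pi(\tau)$ of $H^0(E\otimes\mathcal K)$ is holomorphic, with $\Pi(\tau_0)=iI$. The Gram matrix of the $e_i$ is $S^{-1}$, where $S=\mathrm{Im}\,\Pi$. In blocks of sizes $k$ and $m-k$,
$$u_V=-\tfrac12\log\det(S_{11}-S_{12}S_{22}^{-1}S_{21}).$$
On a holomorphic disc through $\tau_0$ the matrix $S$ is harmonic. Therefore, at $\tau_0$,
$$\nabla u_V=-\tfrac12\mathrm{tr}\,\nabla S_{11},\qquad \Delta u_V=\tfrac12|\nabla S_{11}|^2+|\nabla S_{12}|^2\ \ge\ \tfrac2k|\nabla u_V|^2.\tag{2.1}$$
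Thus on every holomorphic disc $u_V$ is subharmonic, and $e^{-u_V/n}$ is superharmonic.

Let $\omega_1,\dots,\omega_m$ be the orthonormal basis of $H^0(E\otimes\mathcal K)$ corresponding to the $e_i$. By Rauch's formula, the cotangent vector $d\Pi_{ij}$ is a fixed nonzero multiple of the quadratic differential $\langle\omega_i,\omega_j\rangle$. Summing (2.1) over the axes of a relatively compact holomorphic chart of $\mathcal T$, we obtain
$$\Delta u_V\ \ge\ \epsilon\sum_j\|\langle\omega_1,\omega_j\rangle\|^2,\tag{2.2}$$
with $\epsilon$ depending only on the chart.

Let $\mathcal U$ be the space of $n$-Lipschitz functions $u$ on $\mathcal T$, modulo constants, such that $u$ is subharmonic and $e^{-u/n}$ is superharmonic on holomorphic discs. With locally uniform convergence, it is a compact metrizable $\Gamma$-space. Let $\mathcal U_0\subset\mathcal U$ be the closure of the set of all $u_V$, for $\rho\in R$ and $V\neq0$.

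**Proposition (2.3).** *If $g>\dim K$, then no element of $\mathcal U_0$ is constant. If $K=SU(2)$ and $g\geq 2$, then no $u_V$ with $V\ne0$ is constant.*

Proof of (2.3). Let $E'$ be a flat unitary bundle of rank $r$. Suppose that $r(g-1)$ independent sections of $E'\otimes\mathcal K$ generically span a subbundle $\mathcal F$ of rank $s<r$. The Harder–Narasimhan slopes of $\mathcal F$ lie in $[0,2g-2]$, because $\mathcal F$ is generically generated by sections and $E'$ is semistable.

Clifford's theorem [BGN] says that $h^0\le\frac12\deg+\mathrm{rank}$ for semistable bundles with slope in this range. Hence
$$r(g-1)\le h^0(\mathcal F)\le\tfrac12\deg\mathcal F+s\le sg\le(r-1)g.\tag{2.4}$$
So $g\le r$. If $E'$ is irreducible, then it is stable, and $g<r$.

Suppose that $g>\dim K$. We claim that the right side of (2.2) is bounded below, uniformly in $\rho$, $V$ and the point of the chart. If not, pass to a limit, using the compactness of $R$ and elliptic estimates. By Riemann–Roch we obtain $m\ge(g-1)\dim K$ orthonormal holomorphic sections with $\langle\omega_1,\omega_j\rangle=0$ for all $j$. They span a proper subbundle, contrary to (2.4). The resulting inequality $\Delta u\ge\epsilon$ passes to $\mathcal U_0$ in the sense of distributions.

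Now let $K=SU(2)$, and suppose that $u_V$ is constant. If $E$ is reducible, its irreducible summands have rank at most $2\le g$. By (2.4) the sections of $E\otimes\mathcal K$ generate it generically, which contradicts (2.2). So $E$, and hence $\rho$, is irreducible.

By (2.1), $\nabla S_{11}=0$ for every choice of $\tau_0$. Thus each $v\in V$ has constant norm. If a simple closed curve $c$ is the core of an annulus of modulus $t$, the length–area inequality bounds the restriction of $v$ to $c$ by $\|v\|/\sqrt t$. Since $t$ can be arbitrarily large, this restriction vanishes, and $d\,\mathrm{tr}_c(v)=0$. The traces of simple curves generate the ring of invariant functions [GX], and $[\rho]$ is a smooth point. Hence $v=0$, a contradiction. //

### §2.2. Drift.

For a boundary map $\eta$ for $\mathcal U$, and for $p\in P$, define
$$\mathrm{dr}_\eta(p)=\int_B\int\big(u(pq)-u(q)\big)\,d\eta_{\lambda^-(q)}(u)\,dq.$$

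**Proposition (2.5).** *Suppose that the measures $\eta_\lambda$ give no mass to the constant function. Then $\mathrm{dr}_\eta(a_1)>0$. Consequently there is no $\Gamma$-invariant probability measure on the nonconstant elements of $\mathcal U$.*

Proof of (2.5). By $P$-invariance, $\mathrm{dr}_\eta$ is a continuous homomorphism $P\to\mathbb R$. It therefore equals $\mathrm{dr}_\eta(a_1)\log p_{11}$.

Identify $P$ with the hyperbolic plane $SO(2)\backslash G$, so that $p\mapsto pq$ parametrizes a Teichmüller disc. The Busemann function $\log p_{11}$ is strictly subharmonic, and $\mathrm{dr}_\eta$ is an average of subharmonic functions. So $\mathrm{dr}_\eta(a_1)\ge0$.

If equality holds, then almost every function in this average is harmonic. For such a function, $e^{-u/n}$ is both subharmonic and superharmonic on the disc, so $u$ is constant there. Thus for a.e. $(\lambda,u)$, the function $u$ is constant on the backward rays of almost all $q$ with $[\lambda^-(q)]=\lambda$. These rays start at a dense set of points of $\mathcal T$, and they are mutually asymptotic by (iii). Since $u$ is Lipschitz, it is constant, contrary to hypothesis.

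An invariant measure is a constant boundary map. In that case the formula for $\mathrm{dr}_\eta$ defines a homomorphism on all of $G$, which must vanish. //

### §2.3. Invariance.

Consider a random system as in Appendix A, in which the maps of $M$ belong to $\tilde\Gamma$ and the fibers of the stationary measure are carried by $R$. Let $V$ be an invariant field of subspaces of $TM$. Let $\bar V$ be the image of $V\cap Z^1$ in $H_\rho$, and put $V_0=\bar V\cap\bar V^\perp$, using the symplectic form.

By the remarks following (1.1), the spaces $V\cap B^1$, $V/(V\cap Z^1)$ and $\bar V/V_0$ carry invariant volume elements. So the logarithmic Jacobian on $V$ differs by a coboundary from the logarithmic Jacobian on $V_0$, measured in Hodge norms. By (0.5),
$$\Lambda(V)=\text{the mean increment of }u_{V_0}\text{ in one step}.\tag{2.6}$$

Proof of (0.4). Let $m$ be the $P$-invariant measure on $B\times X$ defined by a boundary map $\nu$. Put $m'=\int_{SO(2)}km\,dk$, and let $\mu$ be the law of $ka_1k'$, where $k,k'$ are independent and uniform in $SO(2)$. The rotation-invariant measure on $G/P$ is $\mu$-stationary, and hence so is $m'$.

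Lift $m'$ to $B\times M$, and let $w\in G$ act on the fiber over $q$ by $\tilde\kappa(w,q)$. The lifted measure is stationary, because a $K$-invariant measure on $R$ is determined by its image in $X$.

For fixed $(q,\rho)$, the base point of $wq$ is uniformly distributed on a circle about that of $q$ in the Teichmüller disc. Since $u_{V_0}$ is subharmonic, (2.6) is nonnegative. By (A.1), $m'$ is invariant under the support of $\mu$, and hence under $G$.

Now $a_tm'\to m$ as $t\to\infty$, because $a_t$ contracts almost all of the projective line to the fixed point of $P$. So $m=m'$. Rotation by a right angle exchanges $\lambda^+$ and $\lambda^-$. Hence $\nu_{\lambda^+}=\nu_{\lambda^-}$ for a.e. pair, and $\nu$ is constant. //

## §3. Proof of Equidistribution.

We assume the hypotheses of (0.1). By (1.5) and (0.4), any limit of $m^{T,x}$, along a sequence $T_j\to\infty$, is a single $\Gamma$-invariant measure $\nu$. It is carried by the closure of $\Gamma x$.

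**Proposition (3.1).** *If $Z$ is an invariant subvariety which does not contain $\rho$, then $\nu(Z)=0$.*

Proof of (3.1). We use induction on $\dim Z$. The singular set $Z'$, in which we include the components of lower dimension, is an invariant subvariety of smaller dimension. So $\nu(Z')=0$. Suppose that $\nu(Z)>0$.

*The blow-up.* In $M\setminus Z'$, replace the closed submanifold $Z\setminus Z'$ by its normal sphere bundle. Let $\hat R$ be the closure of $R\setminus Z$ in the resulting space. A point of $\hat R$ over $z\in Z$ is a ray spanned by some $\xi\in T_zM/T_zZ$. In fact $\xi\in Z^1/T_zZ$, because the relator is constant on $R$.

The group $\Gamma$ acts on $\hat R/K$. Let $Y$ be the one-point compactification of this space, and let $Y_Z$ be the part over $Z\setminus Z'$. Apply (1.5) to $x\in Y$, along a subsequence of the $T_j$. We obtain a $P$-invariant measure $\hat m$ on $B\times Y$. Since $\nu(Z')=0$, its fibers give no mass to the point at infinity, and they project to $\nu$.

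*The normal exponent is not positive.* For $A>0$, put
$$\psi_A=\max\big(A,-\log\mathrm{dist}(\cdot,Z)\big),\qquad b_A(\gamma,y)=\psi_A(\gamma y)-\psi_A(y).$$
We have $|b_A(\gamma,\cdot)|\le\max_\pm\log\mathrm{Lip}(\tilde\gamma^{\pm1})$. This function extends continuously to $\hat R/K$. Its value on $Y_Z$ is $-\log(|D\tilde\gamma\,\xi|/|\xi|)$, where $|\cdot|$ is the norm of the normal bundle.

The integral of $b_A(\kappa(a_1,q),y)$ against $m^{T,x}$ telescopes. It is at least $-C_A/T$, because $\psi_A$ is nonnegative and the initial term involves only finitely many points of $\Gamma x$.

The integrand is dominated by an integrable function of $q$, so we may let $T=T_j\to\infty$. Then let $A\to\infty$, so that $b_A\to0$ off $Y_Z$. We obtain
$$\int_{B\times Y_Z}\log\frac{|D\tilde\kappa(a_1,q)\,\xi|}{|\xi|}\;d\hat m\ \le\ 0.\tag{3.2}$$

*The normal exponent is positive.* For $z\in Z\setminus Z'$, put $W_z=T_zZ/B^1\subset H_z$. We claim that $W_z$ is symplectic for $\nu$-a.e. $z$. Otherwise, the map $z\mapsto u_{W_z\cap W_z^\perp}$ would carry a part of $\nu$ to a nonzero finite invariant measure on $\mathcal U$. By (2.3) this measure would be carried by nonconstant functions, contrary to (2.5).

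Hence $Z^1/T_zZ=H_z/W_z$ is equivariantly identified with $W_z^\perp$, and $\xi$ determines a line $V\subset H_z$. A line is isotropic. The map $(z,\xi)\mapsto u_V$ turns the normalized restriction of $\hat m$ to $B\times Y_Z$ into a boundary map $\eta$ for $\mathcal U$. By (2.3) and (2.5), $\mathrm{dr}_\eta(a_1)>0$.

But the increment of $u_V$ and the integrand in (3.2) measure the growth of the same vector in two norms, so they differ by a coboundary. By (0.5), the left side of (3.2) equals $\nu(Z)\,\mathrm{dr}_\eta(a_1)>0$. This is a contradiction. //

Proof of (0.1). By (3.1) and (B.1), every limit $\nu$ equals $\mathrm{vol}$. It remains to pass from the flow to counting. By (1.3), apart from finitely many terms,
$$\frac1T\sum_{\|\gamma\|\le e^T}\|\gamma\|^{-h}\delta_{\gamma x}\ \le\ C\int_\Omega m_q^{T,x}\,dq.\tag{3.3}$$
So every limit of the left side is at most $C\,\mathrm{vol}$.

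On the product of the space of currents with $X$, consider the $\Gamma$-invariant measures
$$N_L=L^{-h}\sum_\gamma\delta_{(\gamma\sigma/L,\ \gamma x)}.$$
By (iv), their limit points belong to the compact convex set $\mathcal N$ of invariant measures with first marginal $c_\sigma d\lambda$. Let $\mathbb P$ be a limit, as $T\to\infty$, of the laws of $N_{e^t}$, with $t$ uniform in $[0,T]$. It is a probability measure on $\mathcal N$.

The barycenter of $\mathbb P$ is homogeneous of degree $h$, so its disintegration over $\mathcal{ML}$ is a boundary map. By (0.4), the barycenter is $c_\sigma d\lambda\times\nu'$, with $\nu'$ invariant. Restricting to $\{i(\cdot,\sigma)\le1\}$ and using (3.3), we find that $\nu'\le C\,\mathrm{vol}$. Therefore $\nu'=\mathrm{vol}$, by [PX].

Next, $d\lambda\times\mathrm{vol}$ is ergodic (compare [FG]). Indeed, if $f(\lambda,y)$ is bounded and invariant, then $f(\lambda^-(q),y)\in L^2(B\times X)$ is fixed by a unipotent subgroup. By the Mautner phenomenon it is fixed by $G$. As in the proof of (0.4), $f$ is then independent of $\lambda$, and so it is constant by [PX].

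The barycenter is thus an extreme point of $\mathcal N$, and $\mathbb P$ is a point mass. This says that $N_{e^t}$ converges in density. Equivalently, along a set $\mathcal L$ of logarithmic density one,
$$N_L\longrightarrow c_\sigma\,d\lambda\times\mathrm{vol}.\tag{3.4}$$
Restricting (3.4) to $\{i(\cdot,\sigma)\le1\}$, whose boundary is null, gives (0.1). //

Proof of (0.2). We first claim that for each $c\in\Gamma c_0$ there is a $\gamma$ with $\gamma c=c_0$ and $\|\gamma\|\le C\ell(c)$.

Fix a hyperbolic metric. Adjoin to the geodesic $c$ the arcs dual to the spine of its complement. There are at most $6g-6$ of them, each of length at most twice the diameter. The resulting graph has length at most $C\ell(c)$, and it cuts $\Sigma$ into discs. Some $\gamma$ with $\gamma c=c_0$ carries it to one of finitely many model graphs. A fixed filling system of curves $\beta$ follows boundedly many edges in each model. So $\|\gamma\|\asymp\ell(\gamma^{-1}\beta)\le C\ell(c)$, as claimed.

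Choose a continuous function $\chi$ on projective currents, with values in $[0,1]$, which is $1$ where $i(\beta,\sigma)\le Ci(\beta,c_0)$ and $0$ where $i(\beta,\sigma)\ge2Ci(\beta,c_0)$. Let $\Gamma_0$ be the stabilizer of $c_0$, and put
$$w(\beta)=\chi(\beta)\Big/\max\Big(1,\sum_{s\in\Gamma_0}\chi(s\beta)\Big).$$
If $\chi(s\beta)\ne0$, then $i(s(\beta+c_0),\sigma)\le 2Ci(\beta,c_0)+\ell(c_0)$. Hence the sum is locally finite wherever $\beta+c_0$ is filling, and $w$ is continuous at a.e. point of $\mathcal{ML}$.

By the claim, $\sum_sw(s\beta)=1$ for $\beta\in\Gamma\sigma$. Therefore
$$L^{-h}\sum_{c\in\Gamma c_0,\ \ell(c)\le L}f(\rho(c))=\int w(\beta)\,\mathbf 1_{\{i(\beta,c_0)\le1\}}\,f(y(c_0))\;dN_L(\beta,y).$$
The integrand is bounded, compactly supported and a.e. continuous. Apply (3.4), and divide by the case $f=1$, for which the limit is positive.

Finally let $K=SU(2)$, and let $c_0$ be nonseparating. By the gluing formula [W], the law of $y(c_0)$ has density proportional to $\sum_\chi\chi(1)^{2-2g}|\chi|^2$ with respect to Haar measure, where the sum is over the irreducible characters. This is the stated distribution. //

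## §4. Random Walks.

In this section $g>\dim K$. We normalize elements of $\mathcal U_0$ by $u(o)=0$.

**Lemma (4.1).** *If $L$ is sufficiently large, then $|\Gamma_L|^{-1}\sum_{\gamma\in\Gamma_L}u(\gamma o)\ge1$ for every $u\in\mathcal U_0$.*

Proof of (4.1). Choose $q\in Q$ at random, with density proportional to $\varphi$. We claim that $\mathbb E\,u(a_Tq)\ge2\epsilon T$ for all large $T$, uniformly in $u$. Otherwise we apply (1.5), with $Y=\mathcal U_0$, to a sequence of counterexamples $(T_j,u_j)$. By telescoping, the limit has $\mathrm{dr}(a_1)\le0$. This contradicts (2.3) and (2.5).

Since $|u(a_Tq)|\le nT+C$, the probability that $u(a_Tq)\ge\epsilon T$ is bounded below. This remains so if we also require that $a_Tq\in\Gamma\Omega'$, for a large compact set $\Omega'$, because the law of $a_Tq$ in $Q/\Gamma$ has bounded density.

By the upper bound in (1.3), there are therefore at least $e^{hT}/C$ elements $\gamma$ with $\|\gamma\|\le Ce^T$ and $u(\gamma o)\ge\epsilon T-C$. So the mean over $\Gamma_L$ of the positive part of $u(\gamma o)$ tends to infinity with $L$, uniformly in $u$.

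On the other hand, $e^{-u/n}$ is superharmonic and $\varphi$ is rotation invariant. Hence $\mathbb E\,e^{-u(a_tq)/n}\le C$. By the lower bound in (1.3),
$$\sum_{e^{t-1}\le\|\gamma\|\le e^t}e^{-u(\gamma o)/n}\le Ce^{ht}.$$
So the mean over $\Gamma_L$ of the negative part is bounded. //

Proof of (0.3). Take $L$ so large that (4.1) holds and the symmetric set $\Gamma_L$ generates $\Gamma$. We apply Appendix A with a one-point base, using the Hodge norms at $o$. By (4.1), the quantity (2.6) is nonnegative. Thus (A.1) shows that stationary measures are invariant.

Now let $y_k=\gamma_k\cdots\gamma_1x$ be a sample path. Consider the subvarieties of (B.1) and their iterated singular sets, together with the associated spaces $Y$ from the proof of (3.1). There are countably many of them. By the law of large numbers for martingales, the following holds almost surely, for $X$ and for each such $Y$: every limit of the empirical measures of $(\gamma_{k+1},y_k)$ is the product of $\mu$ with a stationary measure.

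Let $\nu$ be such a stationary limit on $X$. It is invariant. The proof of (3.1) now applies, with the sum along the path in place of the time integral, and with (4.1) in place of (2.5).

Explicitly, telescoping $b_A$ along the path shows that the mean normal expansion on $Y_Z$ is at most zero. There is no invariant probability measure on $\mathcal U_0$, since the mean of $u(\gamma o)$ would be a homomorphism $\Gamma\to\mathbb R$, hence zero, contrary to (4.1). So $W_z$ is a.e. symplectic. Then (4.1) and (0.5) show that the mean normal expansion is at least $\nu(Z)$.

By induction on dimension, $\nu$ vanishes on all these subvarieties. Hence $\nu=\mathrm{vol}$, by (B.1). //

## Appendix A. A Criterion for Invariance.

The notation in this appendix is independent of the rest of the paper.

Let $M$ be a closed Riemannian manifold of dimension $d$, and let $(A,\mu)$ and $(B,\beta)$ be standard probability spaces. Suppose that each $a\in A$ acts on $B\times M$, jointly measurably, by
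$$a(b,x)=(ab,f_{a,b}x).$$
Here $b\mapsto ab$ is an automorphism of $(B,\beta)$, and the $f_{a,b}$ range over a countable set of diffeomorphisms. We assume that $\log\mathrm{Lip}(f_{a,b}^{\pm1})$ is integrable.

Let $m=\int\delta_b\times\nu_b\,d\beta$ be a stationary probability measure, so that $m=\int a_*m\,d\mu$. A measurable field of subspaces $V(z)\subset T_xM$, where $z=(b,x)$, is *invariant* if $Df_{a,b}V(z)=V(az)$ a.e. For such a field put
$$\Lambda(V)=\iint\log\mathrm{Jac}\big(Df_{a,b}|_{V(z)}\big)\,d\mu\,dm.$$

**Proposition (A.1).** *If $\Lambda(V)\ge0$ for every invariant field $V$, then $a_*m=m$ for a.e. $a$.*

When $A$ is finite and $B$ is a point, this is a theorem of [BEFR], proved there by the factorization method. The idea of exploiting submodularity for boxes in different positions comes from the multislicing estimates of Bénard and He [BH]; see also [BZ].

Proof of (A.1). Write $B_r(x)$ for metric balls. For probability measures $\eta,\nu$ on $M$ we have
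$$\int\frac{\eta(B_{3r}(x))}{\nu(B_r(x))}\,d\nu(x)\le C.\tag{A.2}$$
To see this, exchange the order of integration, and cover a ball of radius $3r$ by boundedly many sets of diameter less than $r$.

Put $F_t(z)=-\log\nu_b(B_{e^{-t}}(x))$ and $F^*=\sup_{T\ge1}F_T/T$. Taking $\eta$ to be Riemannian volume, we find that $F^*$ is bounded in $L^2(\nu_b)$, uniformly in $b$, and that $\limsup F_T/T\le d$ a.e. Taking $\eta=\nu_b$ and using Borel–Cantelli, we find that $F_{t+1}-F_t=O(\log t)$ a.e.

*Step 1: averaging over scales.* Partition $M$ into finitely many Borel sets, each relatively compact in a chart, and use these charts to identify tangent spaces with $\mathbb R^d$. A *body* is a compact convex symmetric neighborhood of $0$. Let $\mathbb B$ be the unit ball. For a body $E$ and large $t$, put
$$\Psi^t_z(E)=\log\nu_b(x+e^{-t}E)+F_t(z),$$
and put $\Psi_z^t(E)=0$ for the remaining $t$.

For some $s=s(E)$, this lies between $F_t-F_{t+s}$ and $F_t-F_{t-s}$. So its averages over $t\in[0,T]$, for $T\geq 1$, are bounded in $L^2(m)$. By Mazur's lemma and a diagonal argument, there are convex combinations $\mathrm{Av}_j$ of the averages with $T\ge j$ such that
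$$\Psi_z(E)=\lim_j\mathrm{Av}_j\Psi^t_z(E)$$
exists a.e., for all rational polytopes $E$. We may assume that the corresponding combinations of $F_T/T$ also converge, to $\alpha(z)\in[0,d]$.

The function $\Psi_z$ is increasing. Telescoping gives
$$\Psi_z(e^sE)=\Psi_z(E)+s\,\alpha(z),\qquad|\Psi_z(\mathbb B)|\le C.\tag{A.3}$$
The first identity is obtained initially for rational data. Squeezing between rational polytopes then shows that the limit exists, and that (A.3) holds, for all bodies.

We claim that, for a.e. $z$,
$$\Psi_z(E)+\Psi_z(E')\le\Psi_z(E\cap E')+\Psi_z(E+E')+2d\log2.\tag{A.4}$$
For any finite measure $\nu$ and compact set $U$ in $\mathbb R^d$, we have
$$\int_U\frac{\nu(x+E)\,\nu(x+E')}{\nu(x+2(E\cap E'))\;\nu(x+2(E+E'))}\,d\nu(x)\le\nu(U+E).$$
Indeed, write the numerator as an integral over $y\in x+E$ and $y'\in x+E'$. The first factor in the denominator is at least $\nu((y+E)\cap(y'+E'))$, and the second is at least $\nu(y+E+E')$. Now integrate over $x$, then over $y'$, and then over $y$.

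Apply this inequality to $e^{-t}E$ and $e^{-t}E'$, and average in $t$. By the inequalities of Jensen and Fatou,
$$\int_U\exp\Big(\Psi(E)+\Psi(E')-\Psi(2(E\cap E'))-\Psi(2(E+E'))\Big)\,d\nu_b\le\nu_b(U).$$
Since $U$ is arbitrary, (A.4) follows, first for rational polytopes and then for all bodies.

*Step 2: entropy.* Let $z_n=(b_n,x_n)$ be the position after $n$ independent steps, and let $f_n$ be the composed diffeomorphism. By the Besicovitch differentiation theorem,
$$\iota_n^t=\log\nu_b\big(f_n^{-1}B_{e^{-t}}(x_n)\big)+F_t(z_n)$$
converges a.e., as $t\to\infty$, to $\iota_n=\log\big(d(f_n)_*\nu_b/d\nu_{b_n}\big)(x_n)$. The limit is understood to be $+\infty$ on the singular part. The negative parts of the $\iota_n^t$ are uniformly integrable, by (A.2). Thus $\mathbb E\,\iota_n\le\liminf_t\mathbb E\,\iota_n^t$.

By stationarity, we may replace $F_t(z_n)$ by $F_t(z)$ in $\mathbb E\,\iota^t_n$. The averages in $t$ of the new integrand are at most $F^*\log\mathrm{Lip}(f_n^{-1})$, which is integrable. For large $t$ we also have
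$$f_n^{-1}B_{e^{-t}}(x_n)\subset x+Ce^{-t}Df_n^{-1}\mathbb B .$$
Applying $\mathrm{Av}_j$ and Fatou's lemma, we obtain
$$\mathbb E\,\iota_n\le\mathbb E\,\Psi_z(Df_n^{-1}\mathbb B)+C.\tag{A.5}$$
The right side is finite, so $(f_{a,b})_*\nu_b\ll\nu_{ab}$ a.e. The chain rule now gives $\mathbb E\,\iota_n=nH$, where $H=\mathbb E\,\iota_1$ is the Furstenberg entropy. We have $H\ge0$, with equality only if $m$ is invariant. So we must prove that $H\le0$.

The differentiation theorem gives the same finite positive density at $x_1$ if we replace balls by the dilates of any rational polytope. It follows that, for a.e. $(a,z)$,
$$\Psi_{az}(Df_{a,b}E)-\Psi_z(E)\quad\text{is independent of }E.\tag{A.6}$$

*Step 3: dimensions along subspaces.* For a subspace $W$ and $s\ge0$, put $W[s]=\mathbb B+e^s(\mathbb B\cap W)$. If $W_1\subset\dots\subset W_k=\mathbb R^d$ and $s_1\ge\dots\ge s_k$, then
$$\Psi_z\Big(\sum_ie^{s_i}(\mathbb B\cap W_i)\Big)\le\sum_{i<k}\Psi_z\big(W_i[s_i-s_{i+1}]\big)+s_k\alpha+Ck.\tag{A.7}$$
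To prove this, apply (A.4) to the body on the left and to $e^{s_2}\mathbb B$. Up to bounded dilations, their sum is $e^{s_2}W_1[s_1-s_2]$, and their intersection is the body on the left with its first term omitted. Now use (A.3) and induction.

The case $W_1=W_2=W$ shows that $s\mapsto\Psi_z(W[s])$ is subadditive up to a constant. Hence the limit
$$D_z(W)=\lim_{s\to\infty}\Psi_z(W[s])/s$$
exists. The function $D_z$ is increasing, with $D_z(0)=0$ and $D_z(\mathbb R^d)=\alpha$. It is equivariant, by (A.6). By (A.4),
$$D_z(W)+D_z(W')\le D_z(W\cap W')+D_z(W+W').\tag{A.8}$$

*Step 4: the Harder–Narasimhan filtration.* Fix $z$, $\theta>0$ and $W$. We claim that $D_z(V)-\theta\dim V$ has a largest maximizer $W^\theta$ among the subspaces $V\subset W$.

By (A.8), if two subspaces come within $\epsilon$ of the supremum, then their sum comes within $2\epsilon$. So in the largest dimension in which the supremum is approached, only one subspace comes sufficiently close. That subspace is a maximizer, and it contains all the others.

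Put $V^\theta(z)=(\mathbb R^d)^\theta$. This field is measurable, by the measurable projection theorem, and it is invariant because $D$ is equivariant. By (A.8), $W^\theta+V^\theta$ is again a maximizer in $\mathbb R^d$, so $W^\theta\subset V^\theta$.

The maximum over $V\subset W$ is a convex function of $\theta$. It equals $D_z(W)$ at $0$, it vanishes at $d$, and its derivative is a.e. $-\dim W^\theta$. Hence
$$D_z(W)\le\int_0^d\dim(W\cap V^\theta)\,d\theta,\quad\text{with equality for }W=\mathbb R^d.\tag{A.9}$$

*Step 5: conclusion.* By Oseledets' theorem, a.e. path has exponents $\chi_1<\dots<\chi_k$ and a flag $W_1\subset\dots\subset W_k$ such that
$$Df_n^{-1}\mathbb B\subset e^{o(n)}\sum_ie^{-n\chi_i}(\mathbb B\cap W_i).$$
By (A.7) and (A.9),
$$\limsup_n\frac1n\Psi_z(Df_n^{-1}\mathbb B)\le\int_0^d\Big(\sum_{i<k}(\chi_{i+1}-\chi_i)\dim(W_i\cap V^\theta)-\chi_k\dim V^\theta\Big)\,d\theta .$$
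Summation by parts identifies the integrand with $-\lim\frac1n\log\mathrm{Jac}(Df_n|_{V^\theta})$, whose expectation is $-\Lambda(V^\theta)$.

The functions on the left are bounded above by Birkhoff averages of an integrable function. We may therefore divide (A.5) by $n$ and pass to the limit. This gives
$$H\le-\int_0^d\Lambda(V^\theta)\,d\theta\le0.\qquad //$$

## Appendix B. Twist Flows.

Here we adapt to singular measures the passage from Dehn twists to continuous groups which underlies [Go] and [PX].

**Proposition (B.1).** *Suppose that the orbit of $x=[\rho]$ is Zariski dense. Then there are invariant subvarieties $Z_1,Z_2,\dots$, none containing $\rho$, with the following property. Any invariant probability measure $\nu$ on the closure of $\Gamma x$ which vanishes on all of them equals $\mathrm{vol}$.*

Proof of (B.1). Let $R_0$ be the component of $R$ containing $\rho$, let $N=\dim R_0$, and write $O(y)=K\tilde\Gamma y$. Let $Z_D$ consist of those $y$ in the Zariski closure of $O(\rho)$ for which the polynomials of degree at most $D$ restrict to a space of smaller dimension on $O(y)$ than on $O(\rho)$. This set is defined by the vanishing of determinants. It is invariant, and it omits $\rho$. If $\nu(Z_D)=0$ for all $D$, then $\nu$-a.e. orbit is Zariski dense.

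It follows that $\nu$ vanishes on every algebraic set of dimension less than $N$. For otherwise choose an irreducible one of positive mass and least dimension. Its distinct translates under $K\times\tilde\Gamma$ meet in null sets, so there are finitely many of them. Their union has positive mass and contains no Zariski dense orbit, which is impossible.

Call an element of $K$ *generic* if it generates a dense subgroup of a maximal torus. The map $y\mapsto y(\alpha_1)$ is a submersion wherever $y(\alpha_2)$ and $y(\beta_2)$ fix only the center of $\mathfrak k$. Such points exist in $R_0$, because the commutator map of a compact connected semisimple group is surjective. The smooth locus of $R_0$ is a connected analytic manifold, so this map is a submersion a.e.

Hence the points at which $y(\alpha_1)$ is not generic form a countable union of semialgebraic sets of dimension less than $N$. Thus, for $\nu$-a.e. $y$, the value at $\alpha_1$ is generic on all of $O(y)$.

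Let $f_1,\dots,f_l$ generate the polynomial class functions on $K$. For $t\in\mathbb R^l$, let $\theta_t:R\to R$ multiply $y(\beta_1)$ on the right by $\exp\sum t_i\nabla f_i(y(\alpha_1))$. When the centralizer of $y(\alpha_1)$ is a maximal torus, these multipliers fill that torus. The Dehn twist about $\alpha_1$ multiplies $y(\beta_1)$ by $y(\alpha_1)$. Disintegrating over the other coordinates, we see that $\nu$ is invariant under $\theta_t$. It is therefore invariant under all the $\tilde\Gamma$-conjugates of $\theta_t$.

For a finite sequence $s=(\theta^1,\dots,\theta^j)$ of such conjugates, put
$$\Theta_{s,y}(k,t_1,\dots,t_j)=k\cdot\theta^j_{t_j}\cdots\theta^1_{t_1}y,\qquad k\in K.$$
Fix a $\nu$-typical $y$. We claim that some $\Theta_{s,y}$ has rank $N$ almost everywhere.

This map is analytic on a connected manifold, so the Zariski closure $I_s$ of its image is irreducible. Choose $s$ so that $\dim I_s$ is maximal. By concatenating sequences, we see that $I_s$ contains every $I_{s'}$. Nonseparating twists generate $\Gamma$, and at each point of $O(y)$ they are realized by the flows. So $I_s\supset O(y)$, and $\dim I_s\ge N$.

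Now let $S$ be the set of points obtained from $y$ by the $j$ successive multiplications, followed by a conjugation, where at each stage we require the relevant centralizer to be a maximal torus and allow any multiplier in it. The set $S$ is semialgebraic, and it lies in the image of $\Theta_{s,y}$. It contains the image of a neighborhood of $t=0$, so it is Zariski dense in $I_s$. Hence $\dim S\ge N$. Sard's theorem and analyticity prove the claim.

Finally let $A\subset R_0$ be a Lebesgue null set. By invariance, $\nu(A)=\int\mathbf 1_A(\Theta_{s,y}(k,t))\,d\nu(y)$ for all $(k,t)$. Averaging over $(k,t)$ with a smooth density, we find that $\nu(A)$ is at most the measure of the set of $y$ for which $\Theta_{s,y}$ nowhere has rank $N$. This tends to zero as we concatenate more and more of the countably many sequences $s$. So $\nu\ll\mathrm{vol}$, and $\nu=\mathrm{vol}$ by [PX]. //
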